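\documentclass[11pt]{amsart}

\usepackage{amssymb, amscd, amsthm, mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{remark}
\newtheorem*{Notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Adele}{\mathbb{A}}
\newcommand{\Hecke}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Sbar}{\overline{S}}
\newcommand{\Ahat}{\widehat{A}}
\newcommand{\integral}{\mathrm{int}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
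\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title[Cycles on Drinfeld modular varieties]
	{Special values of $L$-functions and algebraic cycles on Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analytic rank zero case of the Beilinson-Bloch conjecture for
cuspidal representations in the Chow groups of Drinfeld modular varieties
of any even rank $n$, over any global function field.
Namely, a cuspidal representation $\pi$ of $\GL_{n}$ can occur in codimension $j$
only if $2j = n$ and $L(\pi, 1/2) = 0$.
The result extends to the integral part of higher Chow groups,
and to odd $n$ apart from one possible exception in the middle codimension.
It follows from a Stickelberger theorem for $\GL_{n}$, which relates Frobenius
and Hecke correspondences modulo rational equivalence.
\end{abstract}

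\maketitle


\section{Introduction}

Let $K$ be the function field of a smooth, projective, geometrically connected
curve $C$ over $k = \F_{q}$. Fix a place $\infty$ and an integer $n \ge 2$.
Let $A$ be the ring of functions regular outside $\infty$,
let $\Adele^{\infty} = \Ahat \otimes_{A} K$, and set $G = \GL_{n}(\Adele^{\infty})$.
For a non-zero proper ideal $N$ of $A$, denote by $X_{N}$ the moduli space over $K$
of Drinfeld $A$-modules of rank $n$ with level $N$ structure.
It is smooth and affine of dimension $n - 1$.
We consider the smooth representations
	\[
		\CH^{j}(X)_{\C} = \varinjlim_{N} \CH^{j}(X_{N}) \otimes \C
	\]
of $G$, and more generally the integral part $H^{i}(X, \C(j))_{\integral}$
of motivic cohomology. The latter is spanned by the classes that come from smooth
projective varieties over $k$ (see Section \ref{sec: motivic}),
and it equals $\CH^{j}(X)_{\C}$ for $i = 2j$.

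Let $\pi = \pi^{\infty} \otimes \pi_{\infty}$ be a cuspidal automorphic representation
of $\GL_{n}$ over $K$ whose central character has finite order.
We normalize $L(\pi, s)$ so that its center is $s = 1/2$,
and we say that $\pi$ \emph{occurs} in a representation of $G$
if $\pi^{\infty}$ is a subquotient of it.
If $\pi_{\infty}$ is the Steinberg representation, then $\pi$ occurs in the $l$-adic
cohomology of the tower $(X_{N})$ in degree $n - 1$, together with an irreducible
Galois representation of dimension $n$ \cite{Lau96}, \cite{Laf02}.
The conjectures of Beilinson \cite{Bei87} and Bloch \cite{Blo84},
in the equivariant form described in \cite[Section 1]{LL21}, then predict that
the multiplicity of $\pi$ in $\CH^{j}(X)_{\C}$ is the order of $L(\pi, s)$
at $s = 1/2$ if $2j = n$, and zero otherwise.

\begin{Thm} \label{mainthm}
Let $j \ge 1$. Suppose that $\pi$ occurs in $\CH^{j}(X)_{\C}$,
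or more generally in $H^{i}(X, \C(j))_{\integral}$ for some $i$.
Then $\pi_{\infty}$ is the Steinberg representation, and one of the following holds:
	\begin{enumerate}
		\item[(a)] $2j = n$ and $L(\pi, 1/2) = 0$;
		\item[(b)] $2j = n - 1$, and $L(\pi_{v}, s)$ has a pole at $s = 0$
			for all $v \ne \infty$ with at most one exception.
	\end{enumerate}
\end{Thm}

Thus if $n$ is even and $L(\pi, 1/2) \ne 0$, then $\pi$ occurs in none of the Chow groups.
If $n \ge 3$, then no cuspidal representation occurs in the Chow group of zero-cycles.
There are no hypotheses on $K$, on the characteristic, or on the ramification of $\pi$.

For $n = 2$ and $j = 1$ the motives involved are $1$-motives,
and the vanishing in analytic rank zero is a case of Tate's inequality between
the Mordell-Weil rank and the analytic rank \cite{Tat66}.
Geisser and Suzuki \cite{GS22} express the leading $L$-value of any $1$-motive over $K$
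through Weil-\'etale cohomology, provided that a Tate-Shafarevich group is finite.
In weight $j \ge 2$, formulas of this type rest on finiteness conjectures for
Weil-\'etale motivic cohomology \cite{Gei04}. These conjectures contain a problem
that does not arise for $1$-motives: there is no Mordell-Weil theorem,
and one has to exclude classes that are invisible in $l$-adic cohomology.
Theorem \ref{mainthm} is a statement about such classes, since the vanishing of the
corresponding Selmer groups already follows from Grothendieck's formula for $L$-functions.

The usual way to exclude these classes is the method of
Soul\'e \cite{Sou84}, Geisser \cite{Gei98} and Kahn \cite{Kah03}.
It needs a polynomial equation for Frobenius modulo rational equivalence,
which is available for motives of abelian type.
Recent cases of the Beilinson-Bloch conjecture over $K$ are due to
Broe \cite{Bro25a}, \cite{Bro25b}, who treats powers of CM elliptic curves
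and certain non-isotrivial varieties.
For automorphic motives of higher rank, Kondo-Yasuda \cite{KY12} construct non-zero
classes in the $K$-theory of $X_{N}$. Over number fields, Li-Liu \cite{LL21}
construct non-zero cycles, and \cite{LTXZZ22} bounds Selmer groups.
We know of no earlier upper bound for the cuspidal part of the Chow groups themselves
in arbitrary rank.

We supply the missing equation for Frobenius, with coefficients in the Hecke algebra.
For a locally constant function $\Phi \colon \Mat_{n}(\Ahat) \to \C$ and integers
$m, d \ge 0$, define the following operators on any smooth representation $\rho$ of $G$:
	\[
		\Phi_{m} = \int_{|\det g| = q^{-m}} \Phi(g) \rho(g^{-1}) \, dg,
		\qquad
		\Theta_{d}(\Phi, j) = \sum_{\substack{e, m \ge 0 \\ e + m \le d}} q^{je} \, \Phi_{m}.
	\]
Here $\Phi$ is extended by zero, so each integral is taken over a compact set.

\begin{Thm} \label{thm: annihilation}
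Assume that $\Phi$ has integral zero for the additive Haar measure, and that there
are two distinct places $w_{1}, w_{2} \ne \infty$ modulo which every matrix in the
support of $\Phi$ is invertible.
Then each element of $H^{i}(X, \C(j))_{\integral}$ is killed by $\Theta_{d}(\Phi, j)$
for all sufficiently large multiples $d$ of $n \deg(\infty)$.
For fixed $N$, one bound on $d$ works for all elements of $\CH^{j}(X_{N}) \otimes \C$.
\end{Thm}

The $\Phi_{m}$ are the coefficients of a Godement-Jacquet zeta integral,
and this is how $L(\pi, s)$ enters. We also obtain vanishing after localization,
as considered in \cite{LL21}. Let $\Hecke_{N}$ be the complex spherical Hecke algebra
of the places prime to $N \infty$.

\begin{Cor} \label{cor: localization}
Let $\pi$ be unramified outside $N \infty$, with associated maximal ideal
$\mathfrak{m}_{\pi} \subset \Hecke_{N}$.
Assume that $2j > n$, or that $2j = n$ and $L(\pi, 1/2) \ne 0$.
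Then an element of $\Hecke_{N} \setminus \mathfrak{m}_{\pi}$ annihilates
$\CH^{j}(X_{N}) \otimes \C$.
\end{Cor}

Theorem \ref{thm: annihilation} comes from an identity between correspondences
(Theorem \ref{thm: relation}). Consider all isogenies of bounded degree
between two Drinfeld modules whose characteristics vary independently,
with a prescribed effect $\gamma$ on level structures.
They form a sum of composites of Hecke and Frobenius correspondences.
They are also the solutions of an additive equation in a torsor under a vector bundle.
We extend this equation to a compactification, show that it has no solutions on the
boundary, and conclude that the class of the solution scheme is a multiple of a Chern
class that does not depend on $\gamma$.

The rank one prototype of this identity is Anderson's two-dimensional Stickelberger
theorem \cite{And92}, which builds on Coleman \cite{Col88}.
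The idea of cutting out Hecke correspondences and special cycles from spaces of maps
of vector bundles by a Frobenius equation is used by Yun-Zhang \cite{YZ17},
Feng-Yun-Zhang \cite{FYZ24} and Feng-Khan \cite{FK24}.
Godement-Jacquet $L$-functions are related to the $K$-theory of $X_{N}$ in \cite{KY12}.

Several questions remain open. We give no bound on the multiplicity in case (a).
Case (b) concerns only odd $n$, and we expect that $\pi$ does not occur in that case either.
We do not exclude non-automorphic subquotients,
and we do not treat cycles supported on the boundary of a compactification of $X_{N}$.
In particular, we do not prove that any full Weil-\'etale cohomology group is finitely generated.

\begin{Notation}
We write $\delta = \deg(\infty)$, and $\deg(a) = \dim_{k} A / aA$ for $0 \ne a \in A$.
For a place $v$, the symbols $K_{v}$, $\Order_{v}$, $\varpi_{v}$ and $q_{v}$ stand for
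the completion, its valuation ring, a uniformizer and the size of the residue field.
An ideal $N$ of $A$ is also viewed as a divisor on $C$, and $U(N) \subset \GL_{n}(\Ahat)$
is its principal congruence subgroup. Haar measures give $\GL_{n}(\Order_{v})$ volume $1$.

Products without subscript are taken over $k$. For a $k$-scheme $B$, we write $\sigma$ for
the $q$-th power Frobenius of $B$ and also for $\mathrm{id}_{C} \times \sigma$.
The projection $C \times B \to B$ is $\pr$.
\end{Notation}


\section{Motivic cohomology of Drinfeld modular varieties}
\label{sec: motivic}

Our references for Drinfeld modules are \cite{Dri74} and \cite[Chapter 1]{Lau96}.
A Drinfeld module of rank $n$ over a $k$-scheme $B$ is a line bundle $L$
with a $k$-algebra homomorphism $\varphi$ from $A$ to the ring of $k$-linear
endomorphisms of the group scheme $L$, such that locally
	\[
		\varphi_{a} = \iota(a) + g_{1} \tau + \dots + g_{n \deg(a)} \tau^{n \deg(a)}
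		\qquad (a \ne 0)
	\]
with invertible leading coefficient. Here $\tau(x) = x^{q}$,
and $\iota \colon A \to \Order_{B}$ is the characteristic.
A \emph{morphism} $u \colon \varphi \to \varphi'$ is a $k$-linear homomorphism
$L \to L'$ with $u \varphi_{a} = \varphi'_{a} u$ for all $a$.
We do \emph{not} require $\iota = \iota'$.
For example, $\tau^{e}$ is a morphism $\varphi \to \sigma^{e \ast} \varphi$.
By $\deg u$ we mean the degree in $\tau$.

Set $\Lambda = (N^{-1} / A)^{n}$. Drinfeld modules of characteristic prime to $N$
with an $A$-linear isomorphism $\alpha \colon \Lambda \to \varphi[N]$ are
classified by a smooth affine $k$-scheme $\cX_{N}$ of dimension $n$.
Its generic fiber over $\Spec A$ is $X_{N}$.
A geometric point of $\varprojlim X_{N}$ is a Drinfeld module up to isogeny with a
basis $\eta$ of its adelic Tate module. The group $G$ acts on the right by
$\eta \mapsto \eta g$, and we write $\rho$ for the resulting left action on
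	\[
		H^{i}(X, \C(j)) = \varinjlim_{N} H^{i}(X_{N}, \Z(j)) \otimes \C.
	\]
Motivic cohomology is taken to be higher Chow groups.
As $X_{N}$ is a limit of open subschemes of a smooth $k$-scheme, we have
	\begin{equation} \label{eq: Frobenius}
		\sigma^{\ast} = q^{j} \quad \text{on } H^{i}(X_{N}, \Z(j)) \otimes \C,
	\end{equation}
because Frobenius acts on $K$-theory as the $q$-th Adams operation;
see \cite{Sou84}, \cite{Gei98}.

We define the integral part by alterations, following Scholl \cite{Sch00}.
A \emph{cover of level $N$} is a connected smooth projective $k$-variety $\Sbar$
of dimension $n$ with a generically finite morphism $\nu$ to a projective
compactification of $\cX_{N}$. We write
	\[
		S = \nu^{-1}(\cX_{N}), \qquad S_{K} = \nu^{-1}(X_{N}),
	\]
so that $S_{K} \to X_{N}$ is proper. A class on $X_{N}$ is \emph{integral} if it is a
$\C$-linear combination of classes $\nu_{\ast}(\xi|_{S_{K}})$,
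where $\Sbar$ is a cover of level $N$ and $\xi \in H^{i}(\Sbar, \Z(j))$.

\begin{Prop} \label{prop: integral part}
Integral classes are preserved by pullback along the transition maps and by $G$.
Hence they form a subrepresentation $H^{i}(X, \C(j))_{\integral}$.
For each $N$, there are finitely many covers whose Chow groups span $\CH^{j}(X_{N}) \otimes \C$.
\end{Prop}

\begin{proof}
Let $r \colon X_{N'} \to X_{N}$ be the finite \'etale map defined by an element of $G$.
By base change, $r^{\ast} \nu_{\ast}(\xi|_{S_{K}})$ is the sum of the pushforwards
of $\xi|_{S'}$ over the components $S'$ of $S_{K} \times_{X_{N}} X_{N'}$.
By \cite{dJ96} there is a cover $\Sbar{}''$ of level $N'$ that maps to $\Sbar$
and whose function field is a finite extension of that of $S'$,
compatibly with both projections. Then $S''_{K} \to S'$ is proper and generically finite.
So the pushforward of $\xi|_{S''_{K}}$ is a positive multiple of $\xi|_{S'}$,
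which proves the first assertion.

For the last assertion, choose a cover over each component of $\cX_{N}$.
Restriction from $\Sbar$ to $S_{K}$ is surjective on Chow groups,
and $\nu_{\ast} \nu^{\ast}$ is multiplication by the degree.
\end{proof}

Fix $N$ and $\gamma \in \Mat_{n}(A / N) = \End_{A}(\Lambda)$.
Let $Y_{m}(\gamma)$ be the $K$-scheme classifying two points $(\varphi', \alpha')$,
$(\varphi, \alpha)$ of $X_{N}$ with the same characteristic, together with an isogeny
$\psi \colon \varphi \to \varphi'$ such that $\deg \psi = m$ and $\psi \alpha = \alpha' \gamma$.
Its projections $p_{1}$ (to $\varphi'$) and $p_{2}$ (to $\varphi$) are finite \'etale.
Sending $\psi$ to its matrix $g = \eta'^{-1} \psi \eta$ identifies the fiber of $p_{2}$
over a point $x = (\varphi, \eta)$ with $U(N) \backslash D_{m}(\gamma)$, where
	\[
		D_{m}(\gamma) = \{ g \in G \cap \Mat_{n}(\Ahat) \mid
			g \equiv \gamma \bmod N, \; |\det g| = q^{-m} \}.
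	\]
The image of $g$ under $p_{1}$ is $x g^{-1}$. Hence on classes of level $N$ we have
	\begin{equation} \label{eq: Hecke}
		T_{m}(\gamma) := p_{2 \ast} p_{1}^{\ast}
		= \frac{1}{\vol U(N)} \int_{D_{m}(\gamma)} \rho(g^{-1}) \, dg.
	\end{equation}

Now let the two characteristics vary independently.
On $\cX_{N} \times X_{N}$, write $(\varphi', \alpha')$ and $(\varphi, \alpha)$
for the universal objects of the first and second factors.
Let $I_{d}(\gamma)$ be the functor on schemes over $\cX_{N} \times X_{N}$ given by
	\[
		I_{d}(\gamma) = \{ u \colon \varphi \to \varphi' \mid
			\deg u \le d, \; u \alpha = \alpha' \gamma \}.
	\]

\begin{Prop} \label{prop: isogenies}
If $\gamma \ne 0$, then $I_{d}(\gamma)$ is represented by
	\[
		\coprod_{e + m \le d} Y_{m}(\gamma) \times_{p_{2}, X_{N}, \sigma^{e}} X_{N}.
	\]
In particular, its second projection is finite \'etale, and its first projection factors
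through a finite flat morphism to $X_{N}$.
\end{Prop}

\begin{proof}
Let $u = \sum u_{i} \tau^{i}$ be a point with values in a local ring.
Its reduction is non-zero because $\gamma \ne 0$.
Choose $t \in A \setminus k$ and put $R = n \deg(t)$.
Let $\theta, \theta'$ be the constant terms and $g, g'$ the leading coefficients
of $\varphi_{t}, \varphi'_{t}$. We compare coefficients in $u \varphi_{t} = \varphi'_{t} u$.

If $u_{l}$ is the last non-zero coefficient of $u$, then
$u_{l} (g^{q^{l}} - g' u_{l}^{q^{R} - 1}) = 0$. Hence $u_{l}$ is a unit.
Next let $u_{i}$ be the first non-zero coefficient and $u_{e}$ the first invertible one.
Then $u_{i} (\theta^{q^{i}} - \theta') = 0$,
and $\theta' \equiv \theta^{q^{e}}$ modulo the maximal ideal.
If $i < e$, then $\theta^{q^{i}} - \theta^{q^{e}}$ comes from $K^{\times}$
and is therefore a unit, which forces $u_{i} = 0$. So $i = e$.

Thus, locally on any base, $u = \psi \tau^{e}$ for a unique $e$ and a unique $\psi$
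with invertible constant and leading coefficients.
This $\psi$ is an isogeny $\sigma^{e \ast} \varphi \to \varphi'$, and the constant
terms show that these two Drinfeld modules have the same characteristic.
The level condition reads $\psi \circ \sigma^{e \ast} \alpha = \alpha' \gamma$.
Conversely, each such pair $(e, \psi)$ with $e + \deg \psi \le d$ gives a point of $I_{d}(\gamma)$.
\end{proof}

For a cover $\Sbar$ of level $N$ and $\gamma \ne 0$, set
	\[
		Z_{d}(\gamma) = S \times_{\cX_{N}} I_{d}(\gamma).
	\]
It is finite and flat over $S_{K}$, so it has pure dimension $n - 1$ (or is empty).
It is proper over the second factor $X_{N}$.
Its fundamental cycle therefore pushes forward to a class
	\[
		[Z_{d}(\gamma)] \in \CH^{n}(\Sbar \times X_{N}),
	\]
which we regard as a correspondence from $\Sbar$ to $X_{N}$.

\begin{Prop} \label{prop: action}
For $\xi \in H^{i}(\Sbar, \Z(j))$ we have, with coefficients in $\C$,
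	\[
		[Z_{d}(\gamma)]_{\ast} \xi
		= \sum_{e + m \le d} q^{je} \, T_{m}(\gamma) \, \nu_{\ast}(\xi|_{S_{K}}).
	\]
\end{Prop}

\begin{proof}
By the projection formula, the left-hand side is obtained by flat pullback of
$\xi|_{S_{K}}$ to $Z_{d}(\gamma)$, followed by proper pushforward to $X_{N}$.
By flat base change, this is the same as pulling $\nu_{\ast}(\xi|_{S_{K}})$ back to
$I_{d}(\gamma)$ along the first projection and pushing forward along the second.
By Proposition \ref{prop: isogenies} and base change again, that operation is
$\sum_{e + m \le d} \sigma^{e \ast} T_{m}(\gamma)$. Now use \eqref{eq: Frobenius}.
\end{proof}


\section{Additive equations and Chern classes}
\label{sec: additive}

In this section we compute the class of the solution scheme of an additive equation,
and we describe morphisms of Drinfeld modules by such an equation.

Let $P$ be an integral quasi-projective $K$-scheme, and let $V$ and $W$ be vector bundles
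on $P$ of ranks $r$ and $r + n$. Suppose we are given a linear map $a \colon V \to W$
and an exact sequence of vector bundles
	\[
		0 \to \sigma^{\ast} V \stackrel{b}{\to} W \to Q \to 0.
	\]
Let $\widetilde{V}$ be a $V$-torsor over $P$, and let $s \colon \widetilde{V} \to W$
be a $P$-morphism with
	\begin{equation} \label{eq: additive}
		s(x + y) = s(x) + b(\sigma^{\ast} y) - a(y)
		\qquad (x \in \widetilde{V}, \; y \in V).
	\end{equation}

\begin{Prop} \label{prop: Chern class}
The zero scheme $Z$ of $s$ is finite over $P$.
Assume that $P$ is smooth along the image of $Z$,
and that $Z$ is empty or of pure dimension $\dim P - n$.
Then the pushforward of $[Z]$ to $P$ is rationally equivalent to $q^{r} c_{n}(Q) \cap [P]$.
\end{Prop}

\begin{proof}
A torsor under a vector bundle is smooth and surjective over its base,
and pullback along it is bijective on Chow groups \cite[Theorem 8.3]{Gil81}.
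We may therefore pull back to $\widetilde{V}$, and then to the torsor of splittings of $W \to Q$.
So assume that $\widetilde{V} = V$ and $W = \sigma^{\ast} V \oplus Q$,
and write $s = (s_{1}, s_{2})$.

In local coordinates $y_{1}, \dots, y_{r}$ on $V$, the zero scheme $Y$ of $s_{1}$ is given by
	\[
		y_{i}^{q} = c_{i} + \sum_{l} a_{il} y_{l} \qquad (1 \le i \le r).
	\]
Hence $Y$ is finite and locally free of degree $q^{r}$ over $P$.
The scheme $Z$ is the zero scheme of the section $s_{2}$ of $Q|_{Y}$,
so it is finite over $P$.
Under our assumptions, $Y$ is Cohen-Macaulay along $Z$ and $Z$ has codimension $n$ in $Y$.
Thus $s_{2}$ is a regular section, and $[Z] = c_{n}(Q) \cap [Y]$ on $Y$
by \cite[Proposition 14.1]{Ful98}. The projection formula finishes the proof.
\end{proof}

Note that the class $q^{r} c_{n}(Q) \cap [P]$ depends neither on $\widetilde{V}$ nor on $s$.

Let $(L, \varphi)$ be a Drinfeld module over $B$, and let $M$ be the sheaf of $k$-linear
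homomorphisms $L \to \mathbf{G}_{a}$. Locally $M = \Order_{B} \{ \tau \}$.
An element $c \in A$ acts by $\mu \mapsto \mu \varphi_{c}$, and this makes $M$ a vector
bundle of rank $n$ on $\Spec A \times B$. Left multiplication by $\tau$ is an injective
linear map $\tau \colon \sigma^{\ast} M \to M$, whose cokernel is a line bundle on the
graph $\Gamma$ of the characteristic.
By Drinfeld's construction of elliptic sheaves (\cite{Dri77}, \cite[Section 3]{BS97}),
$M$ extends to vector bundles $\cF_{i}$ on $C \times B$ for $i \in \Z$,
compatibly with base change, with the following properties:
	\begin{itemize}
		\item $\cF_{i} \subset \cF_{i + 1}$, the quotient is an invertible
			$\Order_{B}$-module, and $\cF_{i + n \delta} = \cF_{i}(\infty)$;
		\item $\pr_{\ast} \cF_{i}$ consists of the elements of $M$ of degree at most $i$;
		\item $\tau$ maps $\sigma^{\ast} \cF_{i}$ into $\cF_{i + 1}$,
			isomorphically outside $\Gamma$.
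	\end{itemize}
Let $\varphi'$ be a second Drinfeld module over $B$, with corresponding objects
$M'$, $\cF'_{i}$ and $\tau'$. Let $\cH_{d}(\varphi', \varphi)$ be the sheaf on $C \times B$
of linear maps that send $\cF'_{i}$ into $\cF_{i + d}$ for all $i$. Put
	\[
		\cH = \cH_{0}(\varphi', \varphi), \qquad
		\cH^{+} = \cH_{1}(\sigma^{\ast} \varphi', \varphi),
	\]
and define
	\[
		a \colon \cH \to \cH^{+}, \quad f \mapsto f \circ \tau',
		\qquad
		b \colon \sigma^{\ast} \cH \to \cH^{+}, \quad f \mapsto \tau \circ f.
	\]

\begin{Prop} \label{prop: Hom sheaves} \mbox{}
	\begin{enumerate}
		\item The sheaves $\cH$ and $\cH^{+}$ are vector bundles,
			and their formation commutes with base change.
		\item The map $b$ is an isomorphism outside $\Gamma$.
			Its cokernel is locally free of rank $n$ over $B$.
		\item Let $d = l n \delta$. The rule $f(\mu) = \mu u$ gives a bijection between
			morphisms $u \colon \varphi \to \varphi'$ with $\deg u \le d$ and
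			global sections $f$ of $\cH(l \infty)$ with $a(f) = b(\sigma^{\ast} f)$.
	\end{enumerate}
\end{Prop}

\begin{proof}
(1) Only a neighborhood of $\infty \times B$ needs attention.
After an \'etale base change, $\infty \times B$ is a disjoint union of sections.
Along one of them, the $\cF_{i}$ with $- n \delta \le i \le 0$ define a flag of subbundles
of $\cF_{0} / \varpi_{\infty} \cF_{0}$. Locally we may lift a basis adapted to this flag.
Each $\cF_{i}$ then has a basis obtained by multiplying the lifted vectors by powers of
$\varpi_{\infty}$. The same applies to $\cF'_{i}$.
In these bases, $\cH_{d}(\varphi', \varphi)$ consists of the matrices whose entries are
divisible by prescribed powers of $\varpi_{\infty}$. This proves (1).

(2) By (1), $\sigma^{\ast} \cH = \cH_{0}(\sigma^{\ast} \varphi', \sigma^{\ast} \varphi)$.
Outside $\Gamma$, the map $\tau$ identifies $\sigma^{\ast} \cF_{i}$ with $\cF_{i + 1}$ for all $i$.
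Near $\Gamma$, the cokernel of $b$ is
$(\sigma^{\ast} M')^{\vee} \otimes (M / \tau \sigma^{\ast} M)$.

(3) We have $\cH(l \infty) = \cH_{d}(\varphi', \varphi)$.
The equation says that $f \colon M' \to M$ is $\Order_{B} \{ \tau \}$-linear,
so $f$ is composition with a unique $u \colon L \to L'$.
It is $A$-linear exactly when $u$ is a morphism,
and it raises degrees by at most $d$ exactly when $\deg u \le d$.
The last condition is equivalent to $f(\cF'_{i}) \subset \cF_{i + d}$ for all $i$,
because the chains are periodic and $\cF'_{i}$ is generated by $\pr_{\ast} \cF'_{i}$ for large $i$.
\end{proof}

Suppose that $\varphi$ and $\varphi'$ carry level $N$ structures $\alpha$ and $\alpha'$.
Evaluation $\mu \mapsto \mu \circ \alpha$ is an isomorphism
	\begin{equation} \label{eq: level}
		M / N M \cong \Hom_{k}(\Lambda, \Order_{B}),
	\end{equation}
under which $\tau$ raises values to the $q$-th power.
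Indeed, both sides have the same rank over $B$,
and the map is surjective on geometric fibers by interpolation.
For $\gamma \in \Mat_{n}(A / N)$, let $f_{\gamma}$ be the section of $\cH|_{N \times B}$
that corresponds under \eqref{eq: level} to composition with $\gamma$. Then
	\begin{equation} \label{eq: horizontal}
		a(f_{\gamma}) = b(\sigma^{\ast} f_{\gamma}).
	\end{equation}
In Proposition \ref{prop: Hom sheaves} (3), we have $u \alpha = \alpha' \gamma$
if and only if $f|_{N \times B} = f_{\gamma}$.


\section{A Stickelberger relation in arbitrary rank}
\label{sec: relation}

Let $w_{1}$ and $w_{2}$ be distinct non-zero primes of $A$.
Since the class group of $A$ is finite, some positive power of $w_{1}$ has a generator $t$.
Put $R = n \deg(t)$ and $N_{0} = t w_{2}$, and let $N$ be divisible by $N_{0}$.
Call $\gamma \in \Mat_{n}(A / N)$ \emph{admissible} if it is invertible modulo $w_{1} w_{2}$.

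\begin{Thm} \label{thm: relation}
Let $\Sbar$ be a cover of level $N$. For all sufficiently large multiples $d$ of $n \delta$,
the class $[Z_{d}(\gamma)] \in \CH^{n}(\Sbar \times X_{N})$ is the same for all admissible $\gamma$.
\end{Thm}

\begin{proof}
We work on one connected component of the smooth $K$-scheme $\Sbar \times X_{N}$,
which has dimension $2n - 1$. Let $P^{\circ}$ be its intersection with $S \times X_{N}$.
Over $P^{\circ}$ we have $(L', \varphi', \alpha')$ from the first factor and
$(L, \varphi, \alpha)$ from the second. We will construct a normal scheme $P$,
projective and birational over the component and isomorphic to it over $P^{\circ}$.
The objects $\varphi$, $\alpha$, $\cF_{i}$ and $\Gamma$ are defined over any such $P$.
As $\varphi$ has generic characteristic, $\Gamma$ meets neither $N \times P$ nor $\infty \times P$.

\medskip
\noindent{\bf Step 1:} We extend a multiple of $\varphi'_{t}$.

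\smallskip
The sections $\alpha'(\lambda)$ for $\lambda \in \Lambda[N_{0}]$ generate $L'$,
so they define a morphism from $P^{\circ}$ to a projective space.
Let $P$ be the normalization of the closure of its graph.
Then $L'$ extends to a line bundle on $P$ that is generated by the extensions of these sections.

Trivialize $L'$ locally on $P$, and let $z$ be the inverse of the leading coefficient
of $\varphi'_{t}$. Over $P^{\circ}$ we have
	\begin{equation} \label{eq: monic}
		z \varphi'_{t} = h = \tau^{R} + h_{R - 1} \tau^{R - 1} + \dots + h_{0},
		\qquad
		h(x) = \prod_{\lambda \in \Lambda[t]} (x - \alpha'(\lambda)).
	\end{equation}
The product formula shows that the $h_{i}$ are regular on $P$. So is $z$.
Otherwise, since $P$ is normal, $z$ has a pole along a prime divisor.
For the corresponding absolute value, all coefficients of $\varphi'_{t}$ are then less than $1$,
so $|\varphi'_{t}(x)| < |x|$ whenever $0 < |x| \le 1$.
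But for $0 \ne \lambda \in \Lambda[w_{2}]$, the point $x = \alpha'(\lambda)$ satisfies
$0 < |x| \le 1$ and is fixed by a power of $\varphi'_{t}$. This is a contradiction.

\medskip
\noindent{\bf Step 2:} We extend $\cH$, $\cH^{+}$, $a$ and $b$.

\smallskip
Consider the following vector bundles on $C \times P$:
	\[
		\cA = \bigoplus_{i = 0}^{R - 1} \cF_{i} \otimes L'^{\otimes q^{i}},
		\qquad
		\cA^{+} = \bigoplus_{i = 0}^{R - 1} \cF_{i + 1} \otimes L'^{\otimes q^{i + 1}}.
	\]
Over $P^{\circ}$, evaluation at $1, \tau, \dots, \tau^{R - 1} \in M'$
and at their pullbacks in $\sigma^{\ast} M'$ gives maps $\cH \to \cA$ and $\cH^{+} \to \cA^{+}$.
These elements generate $M'$ over $\Order_{P^{\circ}}[t]$.
So both maps are injective on every fiber of $\pr$, and their cokernels are flat over $P^{\circ}$.
By \eqref{eq: monic}, $a$ and $b$ are the restrictions of the maps
	\begin{align}
		a(f_{0}, \dots, f_{R - 1})
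			&= \Bigl( f_{1}, \dots, f_{R - 1}, \; z t f_{0} - \sum_{i < R} h_{i} f_{i} \Bigr),
			\label{eq: a} \\
		b(\sigma^{\ast} f_{0}, \dots, \sigma^{\ast} f_{R - 1})
			&= (\tau \sigma^{\ast} f_{0}, \dots, \tau \sigma^{\ast} f_{R - 1}).
			\label{eq: b}
	\end{align}
Since $t \cF_{0} \subset \cF_{R}$, Step 1 shows that these formulas define maps
$\cA \to \cA^{+}$ and $\sigma^{\ast} \cA \to \cA^{+}$ on all of $C \times P$.
They do not depend on the trivialization of $L'$.
The second map is injective on fibers and is an isomorphism outside $\Gamma$.

The two flat cokernels define a section over $P^{\circ}$ of a product of Quot schemes,
projective over $P$. Replace $P$ by the normalization of the closure of this section.
Then $\cH$ and $\cH^{+}$ extend to subsheaves of $\cA$ and $\cA^{+}$ with $P$-flat quotients.
We keep their names. They are $P$-flat with torsion-free fibers, hence are vector bundles.
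The subsheaf $\sigma^{\ast} \cH \subset \sigma^{\ast} \cA$ also has a $P$-flat quotient.

A flat quotient has no $\Order_{P}$-torsion.
So membership in any of these three subsheaves can be tested over $P^{\circ}$.
It follows that $a(\cH) \subset \cH^{+}$ and $b(\sigma^{\ast} \cH) \subset \cH^{+}$.
The same test applied to $b^{-1}$ shows that
$b \colon \sigma^{\ast} \cH \to \cH^{+}$ is an isomorphism outside $\Gamma$.
This map is injective on fibers, so its cokernel is $P$-flat.
The direct image $Q$ of the cokernel is thus a vector bundle on $P$,
and its rank is $n$ by Proposition \ref{prop: Hom sheaves} (2).
Nothing so far depends on $d$ or $\gamma$.

\medskip
\noindent{\bf Step 3:} We extend the level condition and form the additive equation.

\smallskip
In the total space of the vector bundle $\pr_{\ast}(\cH|_{N \times P})$,
the equation $\sigma^{\ast} f = b^{-1} a(f)$ defines a finite $P$-scheme.
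By \eqref{eq: horizontal}, $f_{\gamma}$ is a section of it over $P^{\circ}$.
Since $P$ is normal, $f_{\gamma}$ extends to a section over $P$.

By \eqref{eq: level}, the component of index $0$ of $f_{\gamma}$ in $\cA|_{N \times P}$
is a section of $\Hom_{k}(\Lambda, L')$.
Its value at $\lambda \in \Lambda[N_{0}]$ is $\alpha'(\gamma \lambda)$,
because this is true over $P^{\circ}$.
From now on let $\gamma$ be admissible. Then $\gamma$ permutes $\Lambda[N_{0}]$.
By Step 1, this component of $f_{\gamma}$ is therefore non-zero at every point of $P$.

Take $l$ so large that $R^{1} \pr_{\ast}$ vanishes on $\cH(l \infty - N)$ and on
$\cH^{+}(l \infty - N)$, and put $d = l n \delta$. Then
	\[
		V = \pr_{\ast} \cH(l \infty - N), \qquad W = \pr_{\ast} \cH^{+}(l \infty - N)
	\]
are vector bundles whose formation commutes with base change.
As $\Gamma$ avoids $N$ and $\infty$, the map $b$ gives an exact sequence
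$0 \to \sigma^{\ast} V \to W \to Q \to 0$.
The sections of $\cH(l \infty)$ that restrict to $f_{\gamma}$ on $N \times P$
form a $V$-torsor $\widetilde{V}_{\gamma}$. For such a section $f$, put
	\[
		s(f) = b(\sigma^{\ast} f) - a(f).
	\]
This vanishes on $N \times P$, so $s$ is a morphism $\widetilde{V}_{\gamma} \to W$,
and it satisfies \eqref{eq: additive}. Let $Z$ be its zero scheme.
By Proposition \ref{prop: Hom sheaves} (3) and the discussion after it,
the part of $Z$ over $P^{\circ}$ is isomorphic, as a scheme,
to the part of $Z_{d}(\gamma)$ over $P^{\circ}$.

\medskip
\noindent{\bf Step 4:} The scheme $Z$ has no points over $P \setminus P^{\circ}$.

\smallskip
Let $f$ be a point of $Z$ with values in an algebraically closed field $\Omega$,
and let $y$ be its image in $P$. Its components $f_{0}, \dots, f_{R - 1}$ in $\cA(l \infty)$
are elements of $\Omega \{ \tau \}$. Put $u = f_{0}$.
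By Step 3, $u$ is non-zero modulo $N$, so $u \ne 0$.
By \eqref{eq: a} and \eqref{eq: b}, the equation $s(f) = 0$ says that $f_{i} = \tau^{i} u$ and
	\[
		h u = z u \varphi_{t}.
	\]
The ring $\Omega \{ \tau \}$ has no zero divisors and $h$ is monic. Hence $z(y) \ne 0$.
If $\tau^{e}$ is the lowest power occurring in $u$, then the coefficients of $\tau^{e}$ give
$h_{0} / z = \iota(t)^{q^{e}}$ in $\Omega$. This element is transcendental over $k$.

Choose a discrete valuation ring $\Order$ of the function field of $P$ that dominates
$\Order_{P, y}$. Then $\varphi'_{t} = z^{-1} h$ has coefficients in $\Order$
and a unit as leading coefficient. The reduction of $\iota'(t) = h_{0} / z$ is transcendental.
So the valuation is trivial on $\iota'(k(t))$, and hence on $\iota'(K)$.

Let $0 \ne c \in A$. The leading coefficient of $\varphi'_{c}$ is a unit,
as one sees from the top terms of $\varphi'_{c} \varphi'_{t} = \varphi'_{t} \varphi'_{c}$.
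The roots of $\varphi'_{c}$ form a finite set stable under $\varphi'_{t}$,
while $|\varphi'_{t}(x)| = |x|^{q^{R}} > |x|$ for $|x| > 1$.
So these roots are integral, and $\varphi'_{c}$ has coefficients in $\Order$.
Thus $\varphi'$ extends to a Drinfeld module over $\Order$ of generic characteristic.
Its $N$-torsion is finite \'etale, so $\alpha'$ extends as well.
We obtain a morphism $\Spec \Order \to \cX_{N}$.
By separatedness, it agrees with the map to the compactification of $\cX_{N}$ induced by $\nu$.
Therefore the image of $y$ in $\Sbar$ lies in $S = \nu^{-1}(\cX_{N})$, that is, $y \in P^{\circ}$.

\medskip
\noindent{\bf Step 5:} Conclusion.

\smallskip
By Steps 3 and 4, $Z$ is the part of $Z_{d}(\gamma)$ over our component.
It lies over the smooth open subscheme $P^{\circ}$,
and it is empty or of pure dimension $n - 1 = \dim P - n$.
By Proposition \ref{prop: Chern class}, its class on $P$ is
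$q^{\operatorname{rk} V} c_{n}(Q) \cap [P]$, which does not depend on $\gamma$.
Pushing forward to $\Sbar \times X_{N}$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: annihilation}]
By Proposition \ref{prop: integral part}, we may enlarge the level $N$ so that it is
divisible by $N_{0}$ and $\Phi$ factors through $\Mat_{n}(A / N)$.
We may then assume that the given class is $\zeta = \nu_{\ast}(\xi|_{S_{K}})$
for a cover of level $N$.
The hypotheses say that $\Phi$ is supported on admissible matrices and that
$\sum_{\gamma} \Phi(\gamma) = 0$. By \eqref{eq: Hecke} and Proposition \ref{prop: action},
	\[
		\Theta_{d}(\Phi, j) \, \zeta
		= \vol U(N) \cdot \sum_{\gamma} \Phi(\gamma) \, [Z_{d}(\gamma)]_{\ast} \xi.
	\]
This vanishes for large multiples $d$ of $n \delta$ by Theorem \ref{thm: relation}.
The bound on $d$ does not depend on $\xi$,
and finitely many covers suffice for Chow groups. This gives the last assertion.
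\end{proof}


\section{Zeta integrals and $L$-values}
\label{sec: L values}

We now evaluate $\Theta_{d}(\Phi, j)$ on $\pi^{\infty}$.
Let $\pi^{\vee}$ be the contragredient of $\pi$.
For $x \in \pi_{v}$, $x^{\vee} \in \pi_{v}^{\vee}$ and a Schwartz function $\Phi_{v}$
on $\Mat_{n}(K_{v})$, put
	\[
		\mathcal{Z}_{v}(s) = \int_{\GL_{n}(K_{v})} \Phi_{v}(g) \,
			\langle \pi_{v}(g^{-1}) x, x^{\vee} \rangle \, |\det g|^{s + (n - 1)/2} \, dg.
	\]
We use the following results.
	\begin{enumerate}
		\item[(i)] The integrals $\mathcal{Z}_{v}(s)$ converge for large $\re s$ and span
			$L(\pi_{v}^{\vee}, s) \, \C[q_{v}^{\pm s}]$.
			For spherical vectors with $\langle x, x^{\vee} \rangle = 1$ and the characteristic
			function of $\Mat_{n}(\Order_{v})$, the integral equals $L(\pi_{v}^{\vee}, s)$.
			The function $L(\pi^{\vee}, s)$ is a polynomial in $q^{-s}$,
			and it has the same zeros as $L(\pi, 1 - s)$ \cite{GJ72}.
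		\item[(ii)] Every $\pi_{v}$ is tempered, and all zeros of $L(\pi^{\vee}, s)$ satisfy
			$\re s = 1/2$ \cite[Th\'eor\`eme VI.10]{Laf02}.
		\item[(iii)] A tempered representation is induced from discrete series representations
			of groups $\GL_{n_{i}}(K_{v})$, and its $L$-factor is the product of theirs.
			Such a factor is $1$, unless the representation is the twist of the Steinberg
			representation by an unramified unitary character $\chi$.
			In that case it is $(1 - \chi(\varpi_{v}) q_{v}^{-s - (n_{i} - 1)/2})^{-1}$ \cite{Jac79}.
	\end{enumerate}

\begin{Lem} \label{lem: test data}
Let $s_{0} \in \C$. There are $x$, $x^{\vee}$ and $\Phi_{v}$ such that $\Phi_{v}$ is supported
in $\Mat_{n}(\Order_{v})$, has additive integral zero, and
$\mathcal{Z}_{v}(s) / L(\pi_{v}^{\vee}, s)$ does not vanish at $s_{0}$.
\end{Lem}

\begin{proof}
By (i), the value of the quotient at $s_{0}$ is a non-zero trilinear form
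in $(\Phi_{v}, x, x^{\vee})$. Suppose that it vanishes whenever $\int \Phi_{v} = 0$.
Then it equals $(\int \Phi_{v}) \, \beta(x, x^{\vee})$ for a non-zero bilinear form $\beta$.
Replacing $(\Phi_{v}, x)$ by $(\Phi_{v}(g^{-1} \,\cdot\,), \pi_{v}(g) x)$, we find
	\[
		\beta(\pi_{v}(g) x, x^{\vee}) = |\det g|^{s_{0} + (n - 1)/2 - n} \, \beta(x, x^{\vee}).
	\]
So $\pi_{v}$ is one-dimensional, which contradicts (ii) because $n \ge 2$.
Finally, replacing $\Phi_{v}$ by $\Phi_{v}(\varpi_{v}^{-l} \,\cdot\,)$ for large $l$ moves the
support into $\Mat_{n}(\Order_{v})$ and multiplies $\mathcal{Z}_{v}(s)$ by a function without zeros.
\end{proof}

For a finite set $\Sigma$ of places, let
$L^{\Sigma}(\pi^{\vee}, s) = L(\pi^{\vee}, s) \prod_{v \in \Sigma} L(\pi_{v}^{\vee}, s)^{-1}$.
This is a polynomial in $q^{-s}$.

\begin{Prop} \label{prop: two zeros}
Let $j \ge 1$, and suppose that $\pi$ occurs in $H^{i}(X, \C(j))_{\integral}$.
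Let $\Sigma = \{ w_{1}, w_{2}, \infty \}$ consist of three distinct places.
Then $L^{\Sigma}(\pi^{\vee}, s)$ vanishes at $s = - (n - 1)/2$ and at $s = j - (n - 1)/2$.
\end{Prop}

\begin{proof}
Let $s_{0}$ be either of the two numbers. Choose a non-empty finite set $\Sigma'$ of places,
disjoint from $\Sigma$, such that $\pi$ is unramified outside $\Sigma \cup \Sigma'$.
We define $\Phi = \bigotimes \Phi_{v}$, $x = \bigotimes x_{v}$ and
$x^{\vee} = \bigotimes x_{v}^{\vee}$, where $v \ne \infty$, as follows.
For $v = w_{1}, w_{2}$, take $\langle x_{v}, x_{v}^{\vee} \rangle \ne 0$, and let $\Phi_{v}$
be the characteristic function of an open subgroup of $\GL_{n}(\Order_{v})$ that fixes $x_{v}$.
Then $\mathcal{Z}_{v}$ is a non-zero constant.
For $v \in \Sigma'$, take the data of Lemma \ref{lem: test data}.
At the other places, take the spherical data in (i).
This $\Phi$ satisfies the hypotheses of Theorem \ref{thm: annihilation}.

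For large $\re s$ we have
	\begin{align*}
		E(s) &:= \sum_{m \ge 0} \langle \Phi_{m} x, x^{\vee} \rangle \, q^{-m (s + (n - 1)/2)}
			= \prod_{v \ne \infty} \mathcal{Z}_{v}(s) \\
		&\phantom{:}= \mathcal{Z}_{w_{1}} \mathcal{Z}_{w_{2}} \cdot L^{\Sigma}(\pi^{\vee}, s)
			\prod_{v \in \Sigma'} \frac{\mathcal{Z}_{v}(s)}{L(\pi_{v}^{\vee}, s)}.
	\end{align*}
The last expression is a Laurent polynomial in $q^{-s}$, so the sum defining $E(s)$ is finite.
Summing the geometric series in $e$, we get for all large $d$
	\begin{equation} \label{eq: eigenvalue}
		\langle \Theta_{d}(\Phi, j) x, x^{\vee} \rangle
		= \frac{q^{j (d + 1)} E \bigl( j - \tfrac{n - 1}{2} \bigr)
			- E \bigl( - \tfrac{n - 1}{2} \bigr)}{q^{j} - 1}.
	\end{equation}

By assumption, $\pi^{\infty}$ is a quotient of a subrepresentation of $H^{i}(X, \C(j))_{\integral}$.
Apply Theorem \ref{thm: annihilation} to a lift of $x$.
It shows that \eqref{eq: eigenvalue} is zero for infinitely many $d$,
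so both values of $E$ in \eqref{eq: eigenvalue} vanish. In particular $E(s_{0}) = 0$.
By our choice of local data, $L^{\Sigma}(\pi^{\vee}, s_{0}) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
First apply Proposition \ref{prop: two zeros} with places $w_{1}, w_{2}$ at which $\pi$ is unramified.
By (ii), the zeros of $L^{\{ w_{1}, w_{2} \}}(\pi^{\vee}, s)$ have real part $1/2$ or $0$.
Since $- (n - 1)/2 < 0$, the factor $L(\pi_{\infty}^{\vee}, s)$ must have a pole at $- (n - 1)/2$.
By (ii) and (iii), $\pi_{\infty}^{\vee}$ is the Steinberg representation, and so is $\pi_{\infty}$.

As $j \ge 1$, this factor has no pole at $s_{1} = j - (n - 1)/2$. Hence $s_{1}$ is $1/2$ or $0$.
If $s_{1} = 1/2$, then $2j = n$ and $L(\pi^{\vee}, 1/2) = 0$, and (a) follows from (i).

If $s_{1} = 0$, then $2j = n - 1$ and $L(\pi^{\vee}, 0) \ne 0$.
Now apply Proposition \ref{prop: two zeros} with arbitrary $w_{1}, w_{2}$.
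It shows that among any two places other than $\infty$,
at least one has a factor $L(\pi_{v}^{\vee}, s)$ with a pole at $0$.
Since $\pi_{v}$ is unitary, $\pi_{v}^{\vee}$ is its complex conjugate, and (b) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: localization}]
We may assume that $j < n$, because $\dim X_{N} = n - 1$.
Choose distinct places $w_{1}, w_{2}, v_{0}$ prime to $N \infty$, and put $N' = N w_{1} w_{2}$.
For $v \mid N'$, let $\Phi_{v}$ be the characteristic function of the $v$-component of $U(N')$. Let
	\[
		\Phi_{v_{0}} = 1_{\Mat_{n}(\Order_{v_{0}})}
			- q_{v_{0}}^{n^{2}} \, 1_{\varpi_{v_{0}} \Mat_{n}(\Order_{v_{0}})},
	\]
and let $\Phi_{v} = 1_{\Mat_{n}(\Order_{v})}$ at the remaining places.
On $U(N)$-invariant vectors, $\Theta_{d}(\Phi, j)$ acts as $\vol U(N')$ times an element
$\theta_{d} \in \Hecke_{N}$. By Theorem \ref{thm: annihilation}, $\theta_{d}$ kills
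$\CH^{j}(X_{N}) \otimes \C$ for all large multiples $d$ of $n \delta$.

Let $\omega$ be the central character of $\pi$, and let $\Sigma$ be the set of places dividing $N' \infty$.
For large $d$, the value of $\theta_{d}$ modulo $\mathfrak{m}_{\pi}$
is the right-hand side of \eqref{eq: eigenvalue} with
	\[
		E(s) = L^{\Sigma}(\pi^{\vee}, s) \cdot
			\Bigl( 1 - \omega(\varpi_{v_{0}})^{-1} q_{v_{0}}^{n^{2} - n (s + (n - 1)/2)} \Bigr).
	\]
Consider $s = j - (n - 1)/2 \ge 1/2$. The first factor is non-zero there by (i)--(iii)
and our assumption, and the second is non-zero because $j < n$.
Hence $\theta_{d} \notin \mathfrak{m}_{\pi}$ for all large $d$.
\end{proof}


\end{document}
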